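\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Red}{Red}
\renewcommand{\setminus}{\smallsetminus}

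\begin{document}
\title{Functorial desingularization by wild stacks\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Resolution by stacks}
In characteristic 0, allowing the resolution to be a stack leads to a very short algorithm: blow up the worst locus, with suitable weights, and repeat \cite{ATW,McQ}. This paper gives a functorial algorithm in the same spirit in every characteristic. Its stabilizers are finite, but they need not be tame.

We work over a perfect field $k$. Stacks are algebraic, quasi-separated and of finite type over $k$. By a \emph{modification} of a reduced stack $X$ we mean a proper morphism $X'\to X$ with finite diagonal, where $X'$ is normal, which restricts to an isomorphism between dense open substacks.

\subsection{The trouble with weighted centers}
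In positive characteristic the weighted algorithm fails at its first step. W{\l}odarczyk's example \cite{Wlo} is $x^2+y^2z=0$ in characteristic 2. Each closed point of the $z$-axis has a best weighted center, but that center involves the coordinate $x+z^{1/2}y$, and these centers do not fit together along the axis.

Abramovich and Temkin \cite[\S2.2]{AT} pose the challenge of finding a replacement, and raise the possibility that none exists. They prove that tame stacks cannot resolve a pinch point in characteristic 2 while preserving normal crossings \cite[Theorem 1.4.1]{AT}. They ask for a wild modification of the ambient space that does so, preferably one arising from a general procedure \cite[Problem 1.5.2 and \S2.3]{AT}.

\subsection{Functorial resolutions exist in every characteristic}

\begin{theorem}\label{Th:main}
Let $X$ be a reduced stack, let $Z\subset X$ be a nowhere dense closed substack, and let $U$ be the smooth locus of $X\setminus Z$. One can associate to $(X,Z)$ a modification $\rho\colon X^\res\to X$ with the following properties.
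\begin{enumerate}
\item The stack $X^\res$ is smooth.
\item The morphism $\rho$ is an isomorphism over $U$, the complement of $\rho^{-1}(U)$ is a simple normal crossings divisor, and the ideal of $Z$ generates an invertible ideal on $X^\res$.
\item\label{It:functorial} If $X_1\to X$ is smooth and surjective and $Z_1=Z\times_XX_1$, then $X_1^\res=X^\res\times_XX_1$.
\end{enumerate}
\end{theorem}

The proof is completed in Section \ref{Sec:proof}. The emphasis is on \eqref{It:functorial}, and on the fact that $X$ may be any Artin stack. Applying the theorem to $[X/G]$ and pulling back to $X$ gives:

\begin{corollary}
If a smooth algebraic group $G$ acts on $X$ and preserves $Z$, then the action lifts to $X^\res$.
\end{corollary}

Here $G$ may be unipotent, or finite of order divisible by the characteristic.

Resolution by schemes is known up to dimension three \cite{CP}. Perry and Schreieder \cite{PS} sketch a proof when the characteristic is large compared to the dimension, and Mart\'inez-N\'u\~nez \cite{MN} obtains equivariant resolution for torus actions of complexity at most three. Abramovich, Quek and Schober \cite{AQS} carry out the weighted algorithm for plane curves in every characteristic. In arbitrary dimension and characteristic, de Jong's Galois alterations \cite{dJ97} produce a smooth Deligne--Mumford stack over a variety. That stack is birational to the variety only up to a purely inseparable extension, and it depends on many choices. We know of no established functorial or equivariant resolution, by schemes or by stacks, in the generality of Theorem \ref{Th:main}.\footnote{Other approaches to resolution in arbitrary characteristic are announced in \cite{Hu,Tian}. Nothing here depends on them.}

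Theorem \ref{Th:main} does not give a resolution by schemes: the stabilizers may be non-reduced and not linearly reductive. Functoriality is proved only for smooth morphisms that are surjective.

\subsection{Discs in place of centers}
Our invariant has two entries, the multiplicity $e$ and a slope $\delta=b/a$. Near a point where it is maximal, write $X$ as an $e$-sheeted cover of a smooth space with coordinates $y$. We consider weighted polydiscs
$$|y-y_0|\le|\sigma|^a,\qquad |x-h(y-y_0)|\le|\sigma|^b$$
that contain all $e$ sheets lying over their base. Every arc of $X$ not contained in the worst locus lies in a unique smallest such disc. The \emph{wild blowup} $X'\to X$ of Section \ref{Sec:blowup} parametrizes points together with their smallest discs. A disc has no preferred center $y_0$ and no preferred polynomial $h$, and dividing by this unipotent ambiguity produces the wild stabilizers.

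The stack $X'$ maps to the stack $\cB$ of all discs, and the fibers are less singular than $X$. The stack $\cB$ is itself singular. However, it is equisingular along the orbits of the unipotent group, and these orbits are large, so that $\cB$ has smaller \emph{transversal dimension} than $X$. We may therefore resolve $\cB$ by induction and pull back. This induction takes the place of maximal contact; see Section \ref{Sec:algorithm}.

\subsection{Wild umbrellas}
The same mechanism solves the problem of Abramovich and Temkin.

\begin{theorem}\label{Th:umbrella}
Let $k$ have characteristic 2, let $n\ge1$, and let $X_n\subset\AA^3$ be the wild umbrella $x^2+y^2z+xyz^n=0$. There is a modification $\cY\to\AA^3$, with $\cY$ smooth, which is an isomorphism away from the origin, such that the proper transform of $X_n$ and the exceptional divisor together form a normal crossings divisor.
\end{theorem}

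Since the modification is supported at a point, it can be inserted at every pinch point of an embedded surface having one of these \'etale local equations. The proof, in Section \ref{Sec:umbrella}, is an explicit computation and serves as a model for the rest of the paper.

\subsection{Conventions}\label{Sec:conventions}
Let $Y'\to Y$ be a modification which is an isomorphism over $U$, and let $T\to Y$ be a morphism from a reduced stack in which the preimage of $U$ is dense. The \emph{normalized pullback} of $Y'$ is the normalization of the closure of this preimage in $T\times_YY'$. It is a modification of $T$, and its formation commutes with smooth base change.

Modifications are \emph{rigid}: if $T$ is normal, then two lifts $T\to Y'$ are isomorphic in exactly one way. Indeed, their space of isomorphisms is finite over $T$ and is trivial over a dense open. Hence two modifications that map to each other are uniquely isomorphic, and modifications can be glued in the smooth topology.

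An \emph{arc} is a point with values in a ring $\Lambda$ of Hahn series with non-negative real exponents over an algebraically closed extension $\kappa$ of $k$. The fraction field of $\Lambda$ is algebraically closed and spherically complete, and its absolute value takes all positive real values. We write $\fm$ for the maximal ideal, and use the maximum norm on vectors. Every discrete valuation ring containing $k$ is dominated by such a ring. So arcs suffice to test properness, and to test regularity of rational functions on normal schemes. In both tests we may assume that the generic point of the arc lies in a given dense open substack, see \cite[Tag 0CQM]{Stacks}.

\section{Folding the wild umbrella}\label{Sec:umbrella}

In this section $k$ has characteristic 2 and $f=x^2+y^2z+xyz^n$.

\subsection{The construction}

\subsubsection{Approximate branches}
For any $w$ we have
\begin{equation}\label{Eq:shift}
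f=(x+wy)^2+z^n(x+wy)y+(w^2+z^nw+z)y^2 .
\end{equation}
The two branches along the $z$-axis correspond to the two roots of $w^2+z^nw+z$. We do not choose a root. Instead we allow all approximate roots, and divide by the ambiguity.

\subsubsection{The stack}
Let $P\subset\AA^6$, with coordinates $\alpha,\beta,\zeta,x',y',z'$, be the hypersurface
$$\beta^2+\alpha^{2n-1}\zeta^n\beta+\zeta=\alpha^{4n-2}z'.$$
Put $w=\alpha\beta$, and map $P$ to $\AA^3$ by
$$z=\alpha^2\zeta,\qquad y=\alpha y',\qquad x+wy=\alpha^{2n+1}x'.$$
Then $w^2+z^nw+z=\alpha^{4n}z'$, and \eqref{Eq:shift} becomes
\begin{equation}\label{Eq:transform}
f=\alpha^{4n+2}\,(x'^2+\zeta^nx'y'+z'y'^2).
\end{equation}
The group $G=\GG_a\rtimes\GG_m$ acts on $P$ over $\AA^3$. The torus acts on $\alpha,\beta,\zeta,x',y',z'$ with weights $-1,1,2,2n+1,1,4n$. An element $\tau\in\GG_a$ fixes $\alpha,\zeta,y'$ and acts by
$$\beta\mapsto\beta+\alpha^{2n-1}\tau,\qquad x'\mapsto x'+\tau y',\qquad z'\mapsto z'+\tau^2+\zeta^n\tau .$$
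Let $P_+\subset P$ be the invariant open set where $(\zeta,x',y')\ne0$, and let $\cY=[P_+/G]$.

\subsection{Why it works}

\begin{proof}[Proof of Theorem \ref{Th:umbrella}]
\emph{The stack is smooth.} Along $\alpha=0$ the functions $\alpha,\beta,x',y',z'$ are \'etale coordinates on $P$. The locus $\alpha\neq0$ is the product of $\AA^3$ with the space of pairs $(\alpha,w)$, on which $G$ acts simply transitively. So this part of $\cY$ is $\AA^3\setminus\{0\}$, while the divisor $\alpha=0$ maps to the origin.

\emph{It is proper, with finite diagonal.} Let $(x,y,z)\ne0$ be an arc of $\AA^3$, and let $w_0$, $w_0+z^n$ be the two roots. If $|z|\le|\alpha|^2$, then $|w_0|\le|\alpha|$, and the inequality $|w^2+z^nw+z|\le|\alpha|^{4n}$ is equivalent to $|w-w_0|\le|\alpha|^{2n}$. So the lifts of the arc to $P$ are the pairs $(\alpha,w)$ with
$$1\ge|\alpha|\ge\max\big(|z|^{1/2},\ |y|,\ |x+w_0y|^{1/(2n+1)}\big),\qquad |w-w_0|\le|\alpha|^{2n}.$$
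A lift lies in $P_+$ exactly when $|\alpha|$ equals the maximum. Such lifts exist and form one orbit of $G(\Lambda)$. Thus the affine morphism $G\times P_+\to P_+\times_{\AA^3}P_+$ is proper, hence finite, and $\cY\to\AA^3$ is proper.

\emph{The transform has normal crossings.} Away from the origin $X_n$ already has normal crossings, so consider a point of the proper transform with $\alpha=0$. If $\zeta\ne0$, the quadratic form in \eqref{Eq:transform} is nondegenerate in $x',y'$. It then splits \'etale locally into two independent linear forms. If $\zeta=0$ then $y'\neq0$, and the derivative of the form with respect to $z'$ is $y'^2\neq0$. In both cases the form, multiplied by $\alpha$, defines a normal crossings divisor.
\end{proof}

\subsubsection{The stabilizer}
The double curve meets the exceptional divisor where $\alpha=x'=y'=0$ and $\zeta\ne0$. The stabilizer there is $\{\tau^2+\zeta^n\tau=0\}=\ZZ/2\ZZ$, the wild group that \cite[Theorem 1.4.1]{AT} calls for.

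\section{The wild blowup}\label{Sec:blowup}

\subsection{Families}

\subsubsection{Families and their transforms}
Put $\Theta=[\AA^1/\GG_m]$. A \emph{family} is a normal stack $\cX$ with an ordered list $D_1,\dots,D_n$ of effective Cartier divisors, some of which may be empty. We view it as a morphism $\cX\to\Theta^n$, and morphisms of families are morphisms over $\Theta^n$. The family is \emph{smooth} if $\cX\to\Theta^n$ is smooth, that is, if $\cX$ is smooth and the $D_j$ are smooth and transversal. It is \emph{good} if its geometric fibers are generically reduced and have, at each point, the same dimension as $\cX$. Write $\cX^\circ$ for the smooth locus of $\cX\setminus\bigcup D_j$.

A \emph{transform} of $\cX$ is a family $\cX^+\to\Theta^{n^+}$ together with a modification $\cX^+\to\cX$ that covers a given monomial map $\Theta^{n^+}\to\Theta^n$. We require that it be an isomorphism over $\cX^\circ$, and that the preimage of $\cX^\circ$ be $(\cX^+)^\circ$. A rule producing transforms is \emph{functorial} if it commutes with smooth surjective morphisms of families, including the list of divisors and the monomial map.

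\subsubsection{Toric transforms}
Let $\Sigma$ be a simplicial subdivision of $\RR_{\ge0}^n$, with a nonzero lattice vector $v_l$ chosen on each of its rays, $l=1,\dots,n'$. The cones of $\Sigma$ define an open substack $A_\Sigma\subset\Theta^{n'}$, and the $v_l$ define a monomial map $A_\Sigma\to\Theta^n$. This map is a modification: it is the toric stack of \cite{BCS}, divided by the torus. Its normalized pullback to a family is called a \emph{toric transform}.

\begin{proposition}\label{Prop:reduced}
Every family becomes good after a finite sequence of toric transforms.
\end{proposition}

The proof is in the appendix. For each $n$, fix once and for all an enumeration of the countably many sequences of this kind, starting with the empty sequence. Let $\Red(\cX)$ be the result of the first sequence that makes $\cX$ good. Goodness is local in the smooth topology, so $\Red$ is functorial.

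\subsection{Multiplicity and slope}

\subsubsection{Systems of monic polynomials}
Let $S$ be a scheme over a base $V$, with an \'etale morphism $y\colon S\to\AA^m_V$. Let $f=(f_1,\dots,f_N)$ be monic polynomials of degree $e$ in $\cO(S)[t]$. Fix a rational number $\delta=b/a\ge1$, in lowest terms. Let $H$ be the affine space of polynomial maps $h\colon\AA^m\to\AA^N$ of degree less than $\delta$. Taylor expansion at $s\in S$ in the variables $z=y-y(s)$ gives
$$f_i\big(s+z;\ t+h_i(z)\big)=t^e+\sum_{j=1}^e\sum_\alpha c_{ij\alpha}(s,h)\,z^\alpha t^{e-j},$$
where the $c_{ij\alpha}$ are regular functions on $S\times H$. We call $c_{ij\alpha}$ a \emph{low} coefficient if $a|\alpha|<bj$. Let $W_\delta\subset S\times H$ be the common zero locus of the low coefficients, and let $S_\delta$ be its image in $S$. We say that $f$ has \emph{slope at least $\delta$} at the points of $S_\delta$. Allowing $h$ to be a power series would give the same notion, since we may truncate it.

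\begin{lemma}\label{Lem:finite}
The morphism $W_\delta\to S$ is finite and injective on geometric points. In particular $S_\delta$ is closed.
\end{lemma}
\begin{proof}
Let $(s,h)$ be a point of $W_\delta$ over a field, and let $h^{(l)}$ be the homogeneous part of $h$ of degree $l<\delta$. Give $z$ weight $1$ and $t$ weight $l$. The part of weight $le$ of $f_i(s+z;\,t+h_i^{(0)}+\dots+h_i^{(l-1)})$ is $(t-h_i^{(l)})^e$. By induction on $l$ this determines $h$, and shows that $h$ is defined over any valuation ring over which $s$ is defined. So the affine morphism $W_\delta\to S$ is proper.
\end{proof}

\subsubsection{Presentations}
Now let $V$ be a smooth affine scheme of pure dimension. Let $X$ be a normal affine $V$-scheme with generically reduced geometric fibers. A \emph{presentation of degree $e$} of $X$ consists of
\begin{itemize}
\item an affine scheme $S$ with an \'etale morphism $y\colon S\to\AA^m_V$;
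\item a finite $V$-morphism $\pi\colon X\to S$ of generic degree $e$, such that each component of $X$ dominates a component of $S$;
\item generators $x=(x_1,\dots,x_N)$ of the $\cO(S)$-algebra $\cO(X)$.
\end{itemize}
Let $f_i$ be the characteristic polynomial of $x_i$. Since $S$ is normal, $f_i$ has coefficients in $\cO(S)$, and its roots at a geometric point $s$ are exactly the values of $x_i$ on $\pi^{-1}(s)$. The same holds for any function on $X$. Put $X_\delta=\pi^{-1}(S_\delta)$. Over a point $(s,h)$ of $W_\delta$ there is a single point of $X$, namely $(s,h(0))$.

\subsubsection{Discs}
Let $s$ be an arc of $S$. An arc $q$ of $X$ is \emph{near} $s$ if $\pi(q)$ and $s$ have the same image in $V$ and the same reduction. In that case put $z(q)=y(q)-y(s)$. By Hensel's lemma $z(q)$ determines $\pi(q)$, and it takes all values in $\fm^m$.

An arc $(s,h,\sigma)$ of $S\times H\times\AA^1$ is \emph{admissible} if all the low coefficients satisfy
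$$|c_{ij\alpha}(s,h)|\le|\sigma|^{bj-a|\alpha|}.$$
If $|\sigma|<1$, its \emph{disc} is the set of arcs $q$ near $s$ with $|z(q)|\le|\sigma|^a$. If $|\sigma|=1$, its disc is the set of all arcs of $X$ having the same image in $V$ as $s$. We call $|\sigma|$ the \emph{size} of the disc.

\begin{lemma}\label{Lem:horn}
An arc $(s,h,\sigma)$ with $|\sigma|<1$ is admissible if and only if
\begin{equation}\label{Eq:horn}
|x(q)-h(z(q))|\le\max\big(|\sigma|^a,|z(q)|\big)^\delta\qquad\text{for all $q$ near $s$.}
\end{equation}
If $\sigma\ne0$, it suffices to check \eqref{Eq:horn} on the disc.
\end{lemma}
\begin{proof}
Fix $0<r<1$. The roots of a monic polynomial are bounded by $r^\delta$ if and only if its $j$-th coefficient is bounded by $r^{j\delta}$ for all $j$. The supremum of a power series on $|z|\le r$ is its Gauss norm. So $|x-h(z)|\le r^\delta$ holds for $|z|\le r$ if and only if $|c_{ij\alpha}|\le r^{j\delta-|\alpha|}$ for all indices. This is automatic unless the coefficient is low, and for low coefficients it becomes weaker as $r$ grows.
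\end{proof}

The lemma and its proof apply to any tuple of functions $x$, whether or not they generate.

\subsubsection{Multiplicity}\label{Sec:mult}
By the \emph{multiplicity} of a geometric point $\xi$ of $X$ we mean its multiplicity in the geometric fiber of $X\to V$. This morphism is flat at the generic points of its fibers \cite[14.4.4 and 15.2.3]{EGA}, so $\pi$ has degree $e$ on every fiber.

We use the formula for multiplicities in a finite extension and Rees's theorem \cite[\S\S11.2--11.3]{HS}. They show that $\xi$ has multiplicity at most $e$, with equality if and only if two conditions hold: $\xi$ is the only point over $\pi(\xi)$, and $z$ generates a reduction of the maximal ideal of the fiber at $\xi$. By the valuative criterion for integral dependence, these conditions say that $|x(q)-x(\xi)|\le|z(q)|$ for all arcs $q$ near the constant arc $\pi(\xi)$. By Lemma \ref{Lem:horn}, the locus of multiplicity $e$ is therefore $X_\delta$ for $\delta=1$.

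Conversely, let $X\to V$ be equidimensional, with $X$ normal and with generically reduced geometric fibers, and let $\xi$ be a closed point of multiplicity $e$. After a finite extension of $k$ we can choose $y$ to generate a reduction at $\xi$. The local structure of quasi-finite morphisms \cite[18.12.1]{EGA} then gives a presentation of degree $e$ of an \'etale neighborhood of $\xi$. For such a presentation, \emph{the base changes along \'etale neighborhoods of $\pi(\xi)$ are cofinal among the \'etale neighborhoods of $\xi$.}

The next lemma says that discs do not depend on the presentation.

\begin{lemma}\label{Lem:compare}
Let $X_1$ and $X$ have presentations of degree $e$ over $V$, and let $g\colon X_1\to X$ be an \'etale $V$-morphism. Let $(s,h,\sigma)$ be a $T$-point of $S_1\times H_1\times\AA^1$ such that $(s,h)$ maps the set $\{\sigma=0\}$ into $W_\delta$.

Then each point of $\{\sigma=0\}$ has an \'etale neighborhood in $T$ that carries a point $(s',h',\sigma)$ of $S\times H\times\AA^1$ with the following property. Along every arc with $|\sigma|<1$ on which $(s,h,\sigma)$ is admissible, $(s',h',\sigma)$ is admissible, and $g$ maps the first disc bijectively onto the second.
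\end{lemma}
\begin{proof}
We write $z,x$ for the coordinates on $X_1$, and $z',x'$ for those on $X$.

\emph{We define $s'$.} Extend the functions $y\circ g$ and $x'\circ g$ from $X_1$ to functions $\tilde y,\tilde x$ on $S_1\times\AA^{N_1}$. Expanding them along the graph of $h$ gives power series $y_0+\varphi(z)$ and $\psi(z)$ over $T$, where $\varphi(0)=0$. At a point of $\{\sigma=0\}$ the point $\xi=(s,h(0))$ of $X_1$ has multiplicity $e$, and hence so has $g(\xi)$. \'Etale locally we can lift $y_0$ to a point $s'$ of $S$ that agrees with $\pi(g(\xi))$ on $\{\sigma=0\}$.

By \ref{Sec:mult}, the points $\xi$ and $g(\xi)$ are alone in their fibers over $S_1$ and $S$. So along an arc with $|\sigma|<1$, the map $g$ identifies the arcs near $s$ with the arcs near $s'$. Moreover $|z'|=|z|$ on the arcs of the geometric fiber through $\xi$, because both $z$ and $z'$ generate reductions.

Suppose that $(s,h,\sigma)$ is admissible along the arc, and put $r=\max(|\sigma|^a,|z(q)|)$. By \eqref{Eq:horn},
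\begin{equation}\label{Eq:approx}
|z'(q)-\varphi(z(q))|\le r^\delta,\qquad |x'(q)-\psi(z(q))|\le r^\delta .
\end{equation}
By Lemma \ref{Lem:horn} it is enough to find $h'$ with $|x'-h'(z')|\le r^\delta$, and to show that $\max(|\sigma|^a,|z'|)=r$.

\emph{The case $\delta>1$.} Apply \eqref{Eq:approx} to the constant arc at a point of $\{\sigma=0\}$. As $|z'|=|z|$ there, the linear part of $\varphi$ is invertible at that point. Shrink $T$ so that $\varphi$ is invertible, and let $h'$ be the truncation of $\psi\circ\varphi^{-1}$. Both assertions now follow from \eqref{Eq:approx}.

\emph{The case $\delta=1$.} Take $h'=\psi(0)$. We need only show that $|z(q)|>|\sigma|$ implies $|z'(q)|=|z(q)|$. Choose $\lambda$ with $|\lambda|=|z(q)|$, and let $v=(v_z,v_x)$ be the reduction of $\lambda^{-1}(z(q),x(q)-h)$. Then $z'(q)/\lambda$ reduces to $d\tilde y(v)$, and we must show that this is nonzero.

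Let $u$ be a linear form over $\kappa$, and let $f_u$ be the characteristic polynomial of $u(x)$. Apply Lemma \ref{Lem:horn} to $u(x)$. It shows that $\lambda^{-e}f_u(s+\lambda\zeta;\lambda t+u(h))$ has integral coefficients, and that it reduces to the degree $e$ part $F_u(\zeta;t)$ of the expansion of $f_u$ on the geometric fiber at $\xi$. Hence $u(v_x)$ is a root of $F_u(v_z;t)$.

Now make the same computation for the constant arc at $\xi$. There are finitely many arcs $q_l$ of the geometric fiber with $z(q_l)=\lambda v_z$. They give vectors $v^l$, and the roots of $F_u(v_z;t)$ are the values $u(v^l_x)$. Since $u$ is arbitrary, $v=v^l$ for some $l$. Finally $d\tilde y(v^l)\ne0$, because $|z'(q_l)|=|z(q_l)|$.
\end{proof}

\subsubsection{The invariant}\label{Sec:inv}
A \emph{chart} of a good family $\cX\to\Theta^n$ consists of a smooth morphism $V\to\Theta^n$, a smooth morphism $X\to\cX\times_{\Theta^n}V$, and a presentation of $X$ over $V$. Let $\xi$ be a $\bar k$-point of multiplicity $e\ge2$, and choose a chart of degree $e$ around it. Put
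$$\inv(\xi)=(e,\delta),\qquad\text{where $\delta$ is the largest number with $\xi\in X_\delta$.}$$
If $e=1$, put $\inv(\xi)=(1,1)$. In this case $\pi$ is an isomorphism, so the family is smooth at $\xi$. We order the values lexicographically.

\emph{The number $\delta$ exists and lies in $\frac1{e!}\ZZ$.} For a given power series $h$, the best slope is the minimum of $|\alpha|/j$ over the nonzero $c_{ij\alpha}$. So we need only exclude unbounded slopes. In that case the uniqueness in Lemma \ref{Lem:finite} gives a power series $h$ with $f_i=(t-h_i)^e$ for all $i$. The completed fiber is then supported on the graph of $h$. Since it is generically reduced, this forces $e=1$.

\emph{It does not depend on the chart.} Smooth base change on $V$ has no effect, and neither has replacing $X\to S$ by $X\times\AA^1\to S\times\AA^1$. For an \'etale morphism, Lemma \ref{Lem:compare} with $\sigma=0$ gives one inequality, and cofinality gives the other.

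Thus $\inv$ takes values in a well ordered set, and it is upper semicontinuous by Lemma \ref{Lem:finite}. In particular it attains its maximum, on a closed locus. The maximum is $(1,1)$ exactly when the family is smooth.

\subsection{The stack of discs}
For the rest of Section \ref{Sec:blowup} we fix $K=(e,\delta)$ with $e\ge2$. We consider only presentations of degree $e$ on which $\inv\le K$. Then $X_\delta$ is the locus where $\inv=K$, and it is nowhere dense.

\subsubsection{Parameters for discs}
Let $B$ be the normalization of
$$\Spec\ \cO(S\times H\times\AA^1)\Big[\,c_{ij\alpha}/\sigma^{bj-a|\alpha|}\ :\ a|\alpha|<bj\,\Big].$$
Over $\sigma\ne0$ this is $S\times H\times\GG_m$. Its locus $\sigma=0$ maps to $W_\delta$, and hence on points to $X_\delta$.

A \emph{test scheme} is a normal scheme of finite type with a nonzerodivisor $\sigma$. When we speak of the arcs of a test scheme, we mean those with $\sigma\neq0$. A morphism from a test scheme to $S\times H\times\AA^1$ lifts to $B$ if and only if it is admissible along all arcs, and the lift is unique.

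\subsubsection{The family of discs}
Let $I$ be the ideal of the diagonal in $S\times_VS$. The scheme $\Spec\cO(S\times_VS\times\AA^1)[I/\sigma^a]$ is smooth over $S\times\AA^1$ by the first projection. Let $E\to B$ be its pullback. A point of $E$ consists of a point $(s,h,\sigma)$ of $B$ and a second point $s_1$ of $S$. The functions
$$\zeta=(y(s_1)-y(s))/\sigma^a$$
are \'etale coordinates on $E$ over $B$. The fibers over $\sigma=0$ are affine spaces, and on them $s_1=s$.

Let $Z$ be the normalization of the closure of the locus $\sigma\neq0$ in $X\times_SE$, where $E$ maps to $S$ by $s_1$. It is finite of degree $e$ over $E$. A point of $Z$ with values in a test scheme is a pair $(\beta,q)$ of points of $B$ and $X$ such that, along every arc, $q$ lies in the disc of $\beta$.

By Lemma \ref{Lem:horn} the functions $x'=(x-h(\sigma^a\zeta))/\sigma^b$ are regular on $Z$. Their characteristic polynomials $f'_i\in\cO(E)[t]$ have the expansions
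\begin{equation}\label{Eq:rescaled}
f'_i=t^e+\sum_{j,\alpha}c_{ij\alpha}\,\sigma^{a|\alpha|-bj}\,\zeta^\alpha t^{e-j}.
\end{equation}

\subsubsection{Moving a disc}
Put $R=E\times H\times\GG_m$, and let $\eta$ and $\lambda$ denote the last two coordinates. We regard a point of $R$ as an arrow from $(s,h,\sigma)$ to $(s_1,h_1,\lambda\sigma)$, where
$$h_1(z)=h(z+\sigma^a\zeta)+\sigma^b\eta(z/\sigma^a).$$
The last term is a polynomial divisible by $\sigma$, since $\deg\eta<b/a$. By Lemma \ref{Lem:horn} the target is admissible along arcs, and it has the same disc as the source. So the target defines a morphism $R\to B$.

\begin{lemma}\label{Lem:same}
Two arcs of $B$ with $\sigma\ne0$ are joined by an arrow if and only if they have the same size and the same disc. The arrow is then unique. Two points with values in a test scheme are joined by a unique arrow if and only if this condition holds along all arcs.
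\end{lemma}
\begin{proof}
Over $\sigma\ne0$, any two points with the same image in $V$ are joined by a unique arrow. The issue is whether it extends. Suppose the sizes and discs agree. Then $\lambda$ is a unit and $(s,s_1)$ defines an arc of $E$. Both $h$ and $h_1$ approximate $x$ to within $|\sigma|^b$ on the disc, so $\eta$ has Gauss norm at most $1$. This proves the statement for arcs. The statement for test schemes follows by normality.
\end{proof}

The source map $R\to B$ is smooth, so $R$ and its fiber powers over $B$ are test schemes. By the lemma, $R\rightrightarrows B$ is therefore a smooth groupoid.

\begin{definition}
The \emph{stack of discs} is $\cB=[B/R]$.
\end{definition}

It is a normal stack over $V\times\Theta$, and its part $\sigma\ne0$ is an open subscheme of $V$. When $V$ is smooth over $\Theta^n$, we view $\cB$ as a family over $\Theta^{n+1}$.

\subsection{The blowup}

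\subsubsection{Removing the vertex}
The groupoid $R$ acts on $E$ and on $Z$ by changing $\beta$ and keeping $q$. This changes $\zeta$ by an affine substitution, and changes $x'$ by a scalar and a polynomial in $\zeta$. So it preserves the closed set $E_\delta\subset E$ where the system $f'$ has slope at least $\delta$ relative to $B$. Let $Z_+\subset Z$ be the preimage of $E\setminus E_\delta$.

\begin{definition}
The \emph{wild blowup} of $X$ is $X'=[Z_+/R]$.
\end{definition}

It maps to both $X$ and $\cB$, and $X'\times_\cB B=Z_+$. Its part $\sigma\ne0$ is $X\setminus X_\delta$, and its divisor $\sigma=0$ maps into $X_\delta$.

\begin{lemma}\label{Lem:minimal}
An arc $(\beta,q)$ of $Z$ with $\sigma\ne0$ lies in $Z_+$ if and only if no admissible disc of smaller size contains $q$.
\end{lemma}
\begin{proof}
After moving $\beta$ by an arrow we may assume that $s=\pi(q)$. The arc fails to lie in $Z_+$ if and only if, after changing $h$ by an arrow, the low coefficients of \eqref{Eq:rescaled} all lie in $\fm$. In that case $(s,h,\sigma_1)$ is admissible for some $|\sigma_1|<|\sigma|$.

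Conversely, a smaller admissible disc containing $q$ can be written as $(s,h_1,\sigma_1)$. Then $(s,h_1,\sigma)$ is admissible, and it is joined to $\beta$ by Lemma \ref{Lem:same}. Its rescaled low coefficients lie in $\fm$.
\end{proof}

\begin{proposition}
The morphism $X'\to X$ is a modification.
\end{proposition}
\begin{proof}
\emph{The diagonal is finite.} It pulls back to the morphism $R\times_BZ_+\to Z_+\times_XZ_+$. This is affine, because $R$ and $Z$ are affine and $Z_+$ is invariant. Two arcs of $Z_+$ with $\sigma\ne0$ that lie over the same $q$ have the same size, by Lemma \ref{Lem:minimal}. Their discs share the point $q$, so they are equal. By Lemma \ref{Lem:same} the two arcs are joined by an arrow. So the morphism is proper, hence finite.

\emph{Arcs lift.} Let $q$ be an arc of $X$ whose generic point is not in $X_\delta$, and put $s=\pi(q)$. For $\sigma\neq0$, let $H_\sigma\subset H(\Lambda)$ be the set of $h$ for which $(s,h,\sigma)$ is admissible. By Lemma \ref{Lem:same} it is empty or a product of closed balls. It shrinks as $|\sigma|$ decreases, and it is nonempty when $|\sigma|=1$.

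By spherical completeness the nonempty sets $H_\sigma$ have a common point $h$. Then $(s,h,\sigma_0)$ is admissible, where $|\sigma_0|$ is the infimum of their sizes. If $\sigma_0=0$ then $(s,h)\in W_\delta$, contrary to the assumption on $q$. So there is a smallest admissible disc containing $q$, and it gives an arc of $Z_+$.
\end{proof}

\subsection{Changing the chart}

\begin{proposition}\label{Prop:chart}
Let $X_1\to V_1$ and $X\to V$ be presented. Let $V_1\to V$ and $g\colon X_1\to X\times_VV_1$ be smooth, with $g$ a $V_1$-morphism, and let $\xi_1$ be a closed point of $(X_1)_\delta$. After replacing $S_1$ by an \'etale neighborhood of $\pi(\xi_1)$, the following hold.
\begin{enumerate}
\item\label{It:smoothB} There is a smooth morphism $\cB_1\to\cB$ over $V\times\Theta$. It is compatible with the maps from the loci $\sigma=0$ to $X_1$ and $X$. Every geometric point of $\cB$ over $g(\xi_1)$ lifts to a point over $\xi_1$.
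\item\label{It:pullback} We have $X_1'=X'\times_XX_1$, compatibly with the maps to $\cB$.
\end{enumerate}
\end{proposition}
\begin{proof}
All our constructions commute with the base change $V_1\to V$, so assume $V_1=V$. Locally $g$ is an \'etale morphism followed by a projection $X\times\AA^j\to X$. We first prove \eqref{It:smoothB}, in three cases. In each case the morphism sends a disc to its image under $g$.

\emph{Products.} Let $X_1=X\times\AA^1$, with the product presentation and the extra coordinate $z''$. By Lemma \ref{Lem:horn}, a polynomial $h_1(z,z'')$ is admissible if and only if $h=h_1(z,0)$ is admissible and $h_1-h$ is bounded by $|\sigma|^b$ on the disc. So $B_1$ is the product of $B$ with an affine space. Its coordinates are the new coordinate of the center and the rescaled coefficients of $h_1-h$. By Lemma \ref{Lem:same} the projection descends to $\cB_1\to\cB$, and this morphism is smooth and surjective.

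\emph{\'Etale base change of $S$.} Let $X_1=X\times_SS_1$, with $S_1\to S$ \'etale. Then $B_1=B\times_SS_1$, and $R_1$ is open in $B_1\times_\cB B_1$. So $\cB_1\to\cB$ is representable and \'etale, and points lift as required.

\emph{General \'etale morphisms.} Apply Lemma \ref{Lem:compare} with $T=B_1$. It gives morphisms to $B$, defined \'etale locally along $\sigma=0$. By Lemma \ref{Lem:same} they glue with the map to $V$ on $\sigma\ne0$, and they descend to a morphism $\cB_1\to\cB$. The same lemma shows that this construction respects composition.

By cofinality, any closed point of $(X_1)_\delta$ has \'etale neighborhoods $X_3\to X_2\to X_1$ in which $X_2$ is a base change of the presentation of $X$, and $X_3$ is a base change of that of $X_1$. In the sequence
$$\cB_3\to\cB_2\to\cB_1\to\cB,$$
both composites of two consecutive arrows are \'etale, by the previous case. They therefore induce equivalences of deformation groupoids at $\bar k$-points, and hence so does each of the three arrows. Every point of $\cB_1$ over the chosen closed point lifts to $\cB_3$, so $\cB_1\to\cB$ is smooth. Points of $\cB$ lift to $\cB_2$, and hence to $\cB_1$.

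\emph{We prove \eqref{It:pullback}.} Let $T$ be normal, and let $q\colon T\to X$ send no generic point to $X_\delta$. By Lemma \ref{Lem:minimal}, $q$ lifts to $X'$ if and only if, locally in the smooth topology of $T$, there is a point of $B$ whose disc along each arc is the smallest admissible disc containing $q$.

Now fix $\sigma$, and let $q$ be a point of $X_1$ with values in a test scheme, or an arc. Then $q$ lies locally in an admissible disc with parameter $\sigma$ if and only if $g(q)$ does. This is clear in the first two cases. In the third case, one direction is Lemma \ref{Lem:compare}. For the other, lift $q$ and the disc to $X_2$, and apply that lemma to $X_2\to X_1$. So smallest discs correspond to each other. By rigidity, the modifications $X_1'$ and $X'\times_XX_1$ map to each other, and so they coincide. Both resulting maps to $\cB$ are given by the smallest disc containing $g(q)$.
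\end{proof}

\section{The algorithm}\label{Sec:algorithm}

\subsection{Transversal dimension}

\subsubsection{Points that look alike}
Let $\cX\to\Theta^n$ be any family. Let $\theta$ be a $\bar k$-point of $\Theta^n$, and let $\cX_\theta$ be the geometric fiber. Two $\bar k$-points of $\cX_\theta$ are \emph{alike} if they are the images of a single point of $W_\theta$ under two smooth morphisms of families $W\rightrightarrows\cX$. This is an equivalence relation. Let $[\xi]$ be the class of $\xi$, and let $\overline{[\xi]}$ be its closure in $\cX_\theta$.

\begin{definition}
Put $\td(\xi)=\dim_\xi\cX-\dim_\xi\overline{[\xi]}$. The \emph{transversal dimension} $\td(\cX)$ is the maximum of $\td(\xi)$ over all $\theta$ and $\xi$.
\end{definition}

Under a smooth morphism of families, the preimage of a class is a class, and the same holds for closures. So $\td(\xi)$ is preserved by smooth morphisms. In particular it is constant on each class, and it is bounded by the dimension of an atlas.

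In a given fiber, all the points at which the family is smooth are alike, and they have $\td=0$. Conversely, \emph{a good family with $\td=0$ is smooth.} Indeed, each class is then dense in some component of its fiber, and so it contains a smooth point.

\begin{lemma}\label{Lem:noincrease}
If $\cX^+$ is obtained from $\cX$ by a functorial rule, then $\td(\cX^+)\le\td(\cX)$.
\end{lemma}
\begin{proof}
Let $\xi^+\in\cX^+_{\theta^+}$ lie over $\xi\in\cX_\theta$. Suppose that $\xi_1$ and $\xi$ are alike, by means of $W\rightrightarrows\cX$ and a point $w$. After adding a copy of $\cX$ to $W$, we may assume that both maps are surjective. Then $W^+$ is the pullback of $\cX^+$ along either map. The point $(w,\xi^+)$ of $W^+_{\theta^+}$ shows that $\xi^+$ and some point over $\xi_1$ are alike. So $[\xi^+]$ maps onto $[\xi]$.

Restrict to the component of $\cX$ containing $\xi$ and to its preimage in $\cX^+$. These have the same dimension, and in them the closures of classes have pure dimension. The morphism $\cX^+_{\theta^+}\to\cX_\theta$ has finite relative stabilizers, so $\dim\overline{[\xi^+]}\ge\dim\overline{[\xi]}$.
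\end{proof}

\subsubsection{Symmetries of a rescaled fiber}
We return to a presentation of degree $e$ with $\inv\le K=(e,\delta)$. Let $\beta$ be a $\bar k$-point of $B$ with $\sigma=0$, lying over $\xi\in X_\delta$. At $\beta$, the system \eqref{Eq:rescaled} is a tuple $f'_\beta$ of polynomials in $\zeta$ and $t$. Give $\zeta$ weight $a$ and $t$ weight $b$. Then $f'_\beta$ has weighted degree $be$, and its top form $F=(F_i)$ is the weighted initial form of $f(s+z;t+h(z))$.

The arrows with $\lambda=1$ starting at $\beta$ end at points over the same $\xi$. They change $f'_\beta$ by the group $\Gamma$ of substitutions
$$(\zeta,t_i)\mapsto(\zeta+\tau,\ t_i+\eta_i(\zeta)),\qquad \tau\in\AA^m,\quad\eta\in H .$$

\begin{lemma}\label{Lem:stabilizer}
The stabilizer of $f'_\beta$ in $\Gamma$ has dimension at most $m-1$. Hence the targets of these arrows form a set of dimension at least $\dim H+1$.
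\end{lemma}
\begin{proof}
The weighted action of $\GG_m$ normalizes $\Gamma$ and degenerates $f'_\beta$ to $F$. By semicontinuity, it suffices to bound the stabilizer of $F$. That stabilizer has only finitely many points with $\tau=0$, since $\eta_i$ must then be a difference of two roots of $F_i$. So if it has dimension at least $m$, it maps onto the group of all translations $\tau$.

The polynomial $F_i$ has a single zero over $\zeta=0$, and it has order $e$ there. By translation, $F_i$ has order $e$ at each of its zeros. So every irreducible factor of $F_i$ occurs with multiplicity $e$. Thus $F_i=(t-\phi_i(\zeta))^e$, where $\phi_i$ is zero or homogeneous of degree $\delta$. Replacing $h$ by $h+\phi$ now shows that $f$ has slope greater than $\delta$ at $\xi$. This contradicts $\inv(\xi)\le K$.
\end{proof}

The following proposition drives the induction.

\begin{proposition}\label{Prop:td}
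Let $\cX$ be a good family with maximal invariant $K>(1,1)$. Let $\cB$ be the stack of discs of a chart $X\to V$ of degree $e$. Then $\td(\cB)\le\td(\cX)-1$.
\end{proposition}
\begin{proof}
Put $r=\td(\cX)$, so that $r\ge1$. The family $\cB$ is smooth where $\sigma\ne0$. So we consider a geometric fiber $\cB_{(\theta,0)}$ over $\sigma=0$. It has the atlas $B_{\theta,0}$, the fiber of $B\to\Theta^n\times\AA^1$, which has relative dimension $m+\dim H$ over it. Let $\beta\in B_{\theta,0}$ lie over $\xi\in X_\theta$. Let $C\subset B_{\theta,0}$ be the closure of the preimage of the class of $\beta$.

\emph{The class of $\beta$ has a point over every $\xi_1\in[\xi]$.} Choose $W\rightrightarrows\cX$ relating the images of $\xi$ and $\xi_1$. Put
$$W_1=X\times_\cX W\times_\cX X,\qquad V_1=V\times_{\Theta^n}V.$$
Then $W_1$ is smooth over $X\times_VV_1$ for either projection, and it has a point $w_1$ over $(\xi,\xi_1)$. Choose a presentation over $V_1$ of an \'etale neighborhood of $w_1$. Proposition \ref{Prop:chart} gives two smooth morphisms of families $\cB_1\rightrightarrows\cB$. Lift $\beta$ along the first to a point over $w_1$. Its image under the second lies over $\xi_1$ and belongs to the class of $\beta$.

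\emph{We count dimensions.} Points joined by an arrow with $\lambda=1$ are isomorphic in $\cB_{(\theta,0)}$. So by Lemma \ref{Lem:stabilizer}, the fiber of $C$ over every point of $[\xi]$ has dimension at least $\dim H+1$. Since $\dim X=\dim V+m$, we obtain
$$\dim C\ \ge\ \dim\overline{[\xi]}+\dim H+1\ \ge\ \dim V+m-r+\dim H+1 .$$
The closure of the class in $\cB_{(\theta,0)}$ therefore has dimension at least $\dim V-r+1$. As $\cB$ has pure dimension $\dim V$, this gives $\td(\beta)\le r-1$.
\end{proof}

\subsection{The induction}\label{Sec:proof}

\begin{theorem}\label{Th:families}
There is a functorial rule that assigns to every family $\cX$ a smooth transform $\cX^\res$.
\end{theorem}

The number $\td(\cX)$ is invariant under smooth surjective morphisms, so we can construct the rule by induction on it. The induction step is the following.

\begin{proposition}\label{Prop:step}
Assume Theorem \ref{Th:families} for families with $\td<r$. Then there is a functorial rule $\cX\mapsto\cX''$, defined on good non-smooth families with $\td\le r$, such that
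$$\max\inv\big(\Red(\cX'')\big)<\max\inv(\cX).$$
\end{proposition}
\begin{proof}
\emph{We define the transform locally.} Let $K=(e,\delta)$ be the maximal invariant, and let $\cX_K$ be the locus where it is attained. Cover $\cX_K$ by finitely many charts $X_i\to V_i$ of degree $e$, with stacks of discs $\cB_i$ and wild blowups $X_i'$. Put
$$\cB=\Theta^n\sqcup\coprod_i\cB_i .$$
This is a family over $\Theta^{n+1}$, where the last divisor is empty on the first piece. By Proposition \ref{Prop:td} we have $\td(\cB)<r$, so $\cB^\res$ is defined.

Let $X_i''$ be the normalized pullback of $\cB^\res$ along $X_i'\to\cB_i$. Over $\cX\setminus\cX_K$, take the normalized pullback along the map to the first piece $\Theta^n$. In both cases we use the divisors pulled back from $\cB^\res$.

\emph{The local pieces glue.} Suppose that a family $W$ has two smooth morphisms to $\cB$. Then the two pullbacks of $\cB^\res$ to $W$ agree, by functoriality applied to $W\sqcup\cB\rightrightarrows\cB$.

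Near a point over $\cX_K$, cover $X_i\times_\cX X_j$ by a chart over $V_i\times_{\Theta^n}V_j$, and let $W$ be its stack of discs. Proposition \ref{Prop:chart} and the preceding remark identify the pullbacks of $X_i''$ and $X_j''$ to this chart. Away from $\cX_K$, let $W$ be the part $\sigma\ne0$ of $\cB_i$. It maps smoothly both to $\cB_i$ and to $\Theta^n$, so there $X_i''$ agrees with the modification of $\cX\setminus\cX_K$. By rigidity the pieces glue to a modification $\cX''\to\cX$.

This modification is an isomorphism outside $\cX_K\cup\bigcup D_j$, and the preimage of this set is the union of the new divisors. As $\cX_K$ does not meet $\cX^\circ$, it is a transform.

\emph{The rule is functorial.} Take a second collection of charts, leading to a family $\cB^*$. Form the disjoint union of $\Theta^n$, the parts $\sigma\neq0$ of $\cB$ and $\cB^*$, and the stacks of discs of finitely many charts on the overlaps of the two collections. By Proposition \ref{Prop:chart}\eqref{It:smoothB} we can choose these charts so that the union maps smoothly \emph{onto} both $\cB$ and $\cB^*$. So the two resolutions have the same pullback to it, and the gluing argument shows that $\cX''$ does not depend on the charts. If $\cX_1\to\cX$ is smooth and surjective, then charts covering $(\cX_1)_K$ are also charts covering $\cX_K$. Functoriality follows.

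\emph{The invariant drops.} Apply to $\cB^\res$ the sequence of toric transforms that defines $\Red(\cX'')$. The result is a smooth family $\widehat\cB\to\Theta^{\hat n}$, and over $X_i'$ the family $\Red(\cX'')$ is the normalized pullback of $\widehat\cB$.

Let $B,E,Z$ belong to the chart $X_i$. Choose an affine scheme $\widehat V$ smooth over $\Theta^{\hat n}$. Choose an affine scheme $\widehat B$ smooth over $(B\times_\cB\widehat\cB)\times_{\Theta^{\hat n}}\widehat V$. Then $\widehat B$ is smooth over $\widehat V$, and we may assume that it has \'etale coordinates $u$ over $\widehat V$. The scheme $\widehat E=E\times_B\widehat B$ has \'etale coordinates $(\zeta,u)$ over $\widehat V$. The normalized pullback $\widehat Z$ of $Z$ is finite of degree $e$ over $\widehat E$.

Restrict to an affine open subset of $\widehat E$ lying over $E\setminus E_\delta$, and complete $x'$ to a set of generators of $\widehat Z$. This gives a chart of degree $e$ of $\Red(\cX'')$, and such charts cover the part lying over $X_i$. Suppose that a point of this chart has $\inv\ge K$. Then it has multiplicity $e$, and the system $f'$ has slope at least $\delta$ there, in the variables $(\zeta,u)$. Setting $u$ equal to its value at the point, we find that $f'$ has slope at least $\delta$ in the variables $\zeta$. So the point lies over $E_\delta$, a contradiction.

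Over $\cX\setminus\cX_K$, use a chart $X\to S\to V$ with $\inv<K$ in place of $Z\to E\to B$. Either its degree is less than $e$, which bounds the new multiplicities, or its degree is $e$ and $S_\delta$ is empty. In the second case the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:families}]
Let $r=\td(\cX)$. Replace $\cX$ by $\Red(\cX)$. As long as the family is not smooth, replace it by $\Red(\cX'')$. By Lemma \ref{Lem:noincrease} the transversal dimension stays at most $r$. So if $r=0$ the first replacement already gives a smooth family, and if $r>0$ Proposition \ref{Prop:step} applies at each stage. The maximal invariant decreases in a well ordered set, so the process stops. Every stage is functorial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}]
Let $I$ be the ideal of $Z$, and let $J$ be the ideal of the reduced singular locus of $X$. Let $\cX$ be the normalized blowup of $IJ$, viewed as a family with the single divisor defined by $IJ$. Its formation commutes with smooth morphisms. The ideal $I$ is invertible on it, and $\cX^\circ=U$. Take $X^\res=\cX^\res$.
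\end{proof}

\subsubsection{Where the ingredients come from}
Blowing up a maximal locus through a degeneration with a $\GG_m$-action is the method of \cite{ATW,McQ,Wlo}. Describing the multiplicity by characteristic polynomials of finite projections is due to Villamayor \cite{Vil}. The slope is a fiberwise form of Hironaka's $\delta$-invariant \cite{Hir}, and is close to the Samuel slope of Benito, Bravo and Encinas \cite{BBE}. The search for a smallest disc is modelled on Kempf's optimal destabilization \cite{Kempf} and on semistable reduction for $\Theta$-strata \cite{AHH}. Quotients by graded unipotent groups are studied in \cite{BDHK}, and wild analogues of root stacks appear in work of Rydh \cite{Rydh} and Kobin \cite{Kobin}.

\subsubsection{What remains open}
Three questions are not settled here. The first is whether the wild stabilizers can be removed, which would give resolution by schemes. The second is functoriality for open immersions; the obstacle is that toric transforms are chosen globally. The third is a functorial version that preserves normal crossings, as \cite[Theorem 1.3.1]{AT} does in characteristic 0. In that direction we have proved only Theorem \ref{Th:umbrella}.

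\appendix

\section{Reduced fibers over a toric base}

\subsection{From an alteration to a subdivision}
Proposition \ref{Prop:reduced} is a toric variant of the reduced fiber theorem \cite{BLR}. We deduce it from de Jong's theorem \cite[Theorem 4.1]{dJ96}: a variety over a perfect field, with a proper closed subset, has a smooth alteration on which the preimage of the subset is a simple normal crossings divisor. The alteration serves only to show that a suitable subdivision exists. It does not enter the algorithm.

\begin{lemma}\label{Lem:flatten}
Let $X\to\Theta^n$ be an affine scheme of finite type, and let $\cQ$ be a coherent sheaf on $X$. For a suitable $\Sigma$, the strict transform of $\cQ$ on $X\times_{\Theta^n}A_\Sigma$ is flat over $A_\Sigma$.
\end{lemma}
\begin{proof}
The torus $T=\GG_m^n$ acts on the affine scheme $X\times_{\Theta^n}\AA^n$. Homogeneous generators embed this scheme equivariantly, as a locally closed subscheme, in the product of $\AA^n$ with a projective space. The sheaf $\cQ$ extends to an equivariant quotient of a sum of copies of $\cO$ twisted by characters.

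By homogeneity the extension is flat over $T\subset\AA^n$. So it defines an equivariant morphism from $T$ to a projective Quot scheme. The normalized closure of the graph of this morphism is a toric variety, proper and birational over $\AA^n$. On it the strict transform is the pullback of the universal quotient, and so it is flat. Take $\Sigma$ to be a simplicial refinement of its fan.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:reduced}]
Goodness is local in the smooth topology, so we may assume that the family is an affine scheme $X$. Apply de Jong's theorem to each component of $X$. We obtain an alteration $Y\to X$ such that $Y\to\Theta^n$ is the composite of a smooth morphism $Y\to\Theta^r$ and a monomial map. Let $\phi\colon\ZZ^r\to\ZZ^n$ be the matrix of exponents.

\emph{We first make $Y$ good,} following Abramovich and Karu \cite[\S\S4--5]{AK}. Choose $\Sigma$ so that $\phi(F)$ is a union of cones of $\Sigma$ for every face $F$ of $\RR^r_{\ge0}$. Choose the ray generators so that each one that lies in $\phi(F)$ lies in $\phi(F\cap\ZZ^r)$.

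Consider a cone of $\Sigma$, with matrix of generators $v\colon\ZZ^l\to\ZZ^n$. Over this cone, the normalized pullback of $Y$ is modelled, in the smooth topology, on the projection to $\AA^l$ of the toric variety with lattice $\ZZ^r\times\ZZ^l$ and cone
$$C=\{(p,p')\in\RR^r_{\ge0}\times\RR^l_{\ge0}\ :\ \phi(p)=v(p')\}.$$
By our choices, each face $C'$ of $C$ maps onto a face $F'$ of $\RR^l_{\ge0}$, surjectively on lattice points. The fibers of the orbit of $C'$ over the orbit of $F'$ have dimension $r-(\dim C'-\dim F')$. This is at most $r$. If it equals $r$, then $C'\to F'$ is an isomorphism of lattice cones, and the projection is smooth along the orbit. So the transform $Y_1$ of $Y$ is equidimensional over $A_\Sigma$, and it is smooth at the generic points of its fibers.

\emph{We descend to $X$.} Let $X_1$ be the corresponding transform of $X$. Replace it by an affine atlas, and replace $Y_1$ by its pullback. The morphism $\mu\colon Y_1\to X_1$ is proper, surjective and generically finite, so $X_1$ is equidimensional over the base. Let $U\subset X_1$ be the open set over which $\mu$ is finite and $Y_1$ is smooth over the base. A point of $Y_1$ lying over a generic point of a fiber of $X_1$ is a generic point of its own fiber, for reasons of dimension. So $U$ contains the generic points of all fibers of $X_1$.

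Apply Lemma \ref{Lem:flatten} to $\cQ=\mu_*\cO_{Y_1}/\cO_{X_1}$, and let $X_2$ be the resulting toric transform of $X_1$. It is finite over the base change of $X_1$. So it is equidimensional over the new base, and the generic points of its fibers lie over $U$. Over $U$, after the base change, there is an exact sequence
$$0\to\cA\to\mu_*\cO_{Y_2}\to\cQ'\to0,$$
where $Y_2$ is the base change of $Y_1$ and $\cQ'$ is the strict transform of $\cQ$. The kernel $\cA$ consists of the sections that generically lie in $\cO_{X_1}$. Since $Y_2$ is smooth over $U$'s new base, it is normal, and so $\cA=\cO_{X_2}$.

As $\cQ'$ is flat over the base, the sequence remains exact on geometric fibers. The fibers of $\cA$ are thus subrings of reduced rings. So the fibers of $X_2$ are reduced over $U$, and $X_2$ is good.
\end{proof}

\end{document}
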